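# The associated variety of a simple quasi-lisse vertex algebra is irreducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Arakawa–Moreau conjecture that a simple quasi-lisse vertex operator algebra of CFT type has irreducible associated variety. The proof also covers superalgebras. We further show that the normalization of the associated variety is a conical symplectic singularity, and that every such algebra becomes self-dual after a shift of its conformal vector.

## 1. Introduction

A *VOA of CFT type* will mean a complex vertex superalgebra with a conformal vector such that
$$V=\bigoplus_{\Delta\in\frac1N\mathbb Z_{\ge0}}V_\Delta,\qquad V_0=\mathbb C\mathbf 1,$$
for some $N\geq1$. No relation between parity and weight is assumed.

Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$. The quotient $R_V=V/C_2(V)$ is a Poisson superalgebra. The reduced spectrum of its even part is the *associated variety* $X_V$. The algebra $V$ is *quasi-lisse* if $R_V$ is finitely generated and $X_V$ has finitely many symplectic leaves. In that case homogeneous lifts of generators of $R_V$ strongly generate $V$, and each $V_\Delta$ is finite-dimensional.

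Arakawa and Kawasetsu [AK] introduced this condition and derived modular differential equations for characters. Hao Li [L] extended the theory to superalgebras, twisted modules and correlation functions. Modular invariance is studied in [AEL]. A main motivation is the expectation that, for a vertex algebra coming from a four-dimensional superconformal theory, $X_V$ is the Higgs branch [BR]. The basic conjecture on the geometry of $X_V$ is the following.

**Conjecture** (Arakawa–Moreau [AM1, Conjecture 1(2)], [AM2, Conjecture 1]). *If $V$ is a simple quasi-lisse VOA of CFT type, then $X_V$ is irreducible.*

This is the vertex algebra analogue of the irreducibility theorem for primitive ideals, due to Borho–Brylinski and Joseph [J] and generalized by Ginzburg [Gi].

**Previous results.** To my knowledge, the conjecture was known only for families in which $X_V$ has been computed. These include:

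- affine vertex algebras at admissible levels [A];
- the non-admissible examples and Drinfeld–Sokolov reductions treated in [AM2];
- quasi-lisse affine vertex algebras of rank at most six and of types $E_7,E_8$, whose associated varieties were determined by Adamović, Dai and Sun [ADS];
- several families arising from gauge theory [AFM, ArDS].

The general description of $X_V$ for simply laced affine vertex algebras proposed in [SYZ] is conjectural.

**New results.**

**Theorem A.** *Let $V$ be a simple quasi-lisse VOA of CFT type. Then $X_V$ is irreducible, and hence is the closure of one symplectic leaf. Its normalization has symplectic singularities; in particular, the normalization is Gorenstein with rational singularities.*

A normal variety has *symplectic singularities* [B] if its smooth locus carries a symplectic form that extends regularly to a resolution. The second assertion of Theorem A comes from a general result in Poisson geometry. A *conical Poisson variety* is the spectrum of a reduced, finitely generated Poisson algebra $A$ graded by $\frac1N\mathbb Z_{\geq0}$, with $A_0=\mathbb C$ and $\{A_i,A_j\}\subset A_{i+j-1}$.

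**Theorem B.** *The normalization of an irreducible conical Poisson variety with finitely many symplectic leaves has symplectic singularities.*

The conjecture does not assume that $V$ is self-dual. We reduce to that case as follows.

**Theorem C.** *Let $V$ be as in Theorem A. There is an even $h\in V_1$ such that, after adding $L_{-1}h$ to the conformal vector, $V$ is a $\frac12\mathbb Z_{\ge0}$-graded VOA of CFT type with a nondegenerate invariant bilinear form.*

Use this new grading. A *conic* is a morphism $\gamma:\mathbb A^1\to X_V$ such that $f(\gamma(\zeta))$ has degree at most $2j$ for every function $f$ of weight $j$. The coefficients of $\zeta^{2j}$ define a point $\gamma(\infty)\in X_V$.

**Theorem D.** *For a general pair $(x,y)\in X_V\times X_V$ there is a conic with $\gamma(0)=x$ and $\gamma(\infty)=y$.*

On a hyperkähler cone, such curves come from complexified twistor lines. Here we obtain them from the vertex algebra alone.

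**Method.** Self-duality turns a point $y\in X_V$ into a vector in the completion of $V$, similar to Gaiotto's irregular vectors [Gai]. Its matrix coefficients generate a nonzero $\mathcal D$-module on each component $Y$ of $X_V$. In a classical limit, the relations of this module describe either a conic from $Y$ to $y$ or a pair of lines. Theorem B constrains the lines. Gabber's involutivity theorem then forces a conic to exist, and so $y\in Y$. The last step uses the idea of slopes of $\mathcal D$-modules, due to Laurent, in a Gröbner basis form inspired by [ACG].

## 2. Proof of Theorem B

We use three standard facts.

- A Poisson variety has finitely many leaves if and only if every irreducible closed Poisson subvariety is generically symplectic (see [BG]).
- The irreducible components of a Poisson variety, and those of its singular locus, are Poisson subvarieties.
- The bracket extends to the normalization [Ka].

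The normalization again has finitely many leaves, since each of its irreducible Poisson subvarieties maps finitely onto a Poisson subvariety downstairs. The normalization of an irreducible conical variety is conical.

We also need a known refinement of Flenner's extension theorem; compare [KRT, Appendix A].

**Lemma 2.1.** *Let $X$ be normal, with rational singularities outside a closed set $T$ of codimension at least $3$. Every $1$-form on $X_{\rm reg}$ extends to a resolution $\pi:\widetilde X\to X$.*

*Proof.* The form extends over $X\setminus T$ by [KS, Corollary 1.8]. Let $d=\dim X$ and
$$\mathcal C=\operatorname{gr}^F_{-1}\operatorname{DR}(IC_X)[1-d],$$
where $IC_X$ is the intersection Hodge module. As shown in [KS], $\mathcal C$ has no negative cohomology and $\mathcal H^0\mathcal C=\pi_*\Omega^1_{\widetilde X}$. By self-duality of $IC_X$, its Grothendieck dual is $\mathbb D\mathcal C=\operatorname{gr}^F_{1-d}\operatorname{DR}(IC_X)[d-1]$, which lies in degrees $k\le1-d$.

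By [KS, Proposition 6.4], sections of $\mathcal H^0\mathcal C$ extend across $T$ if $\dim(T\cap\operatorname{Supp}\mathcal H^k\mathbb D\mathcal C)\le-k-2$ for all $k$. This holds because $\dim T\le d-3$. ∎

We prove Theorem B by induction on dimension. We may assume that $X$ is normal of dimension $2n>0$. The bracket is nondegenerate on $X_{\rm reg}$, since its degeneracy divisor would otherwise give a Poisson subvariety of odd dimension. Let $\omega$ be the symplectic form. It has weight $1$, so $\omega^n$ is a generator of the canonical sheaf of weight $n$.

Choose a $\mathbb G_m$-equivariant projective log resolution $\pi:\widetilde X\to X$ that is an isomorphism over $X_{\rm reg}$. We write $K$ for canonical sheaves.

**Step 1: $H^1(\widetilde X,\mathcal O)$ has no negative weights.**

The action on $X$ extends to a morphism $\mathbb A^1\times X\to X$. Resolve the closure of the graph of the induced rational map $\mathbb A^1\times\widetilde X\dashrightarrow\widetilde X$. This gives a smooth variety $W$, proper and birational over $\mathbb A^1\times\widetilde X$, with a morphism to $\widetilde X$. The coaction of $\mathbb G_m$ on $H^1(\widetilde X,\mathcal O)$ therefore factors through
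$$H^1(W,\mathcal O)=\mathbb C[\lambda]\otimes H^1(\widetilde X,\mathcal O).$$

**Step 2: a class of weight $-1$.**

Let $Z$ be a codimension-two component of $S=\operatorname{Sing}X$, with generic point $z$. Choose an irreducible exceptional divisor $D$ dominating $Z$. It is smooth and $\mathbb G_m$-stable.

By induction, the symplectic volume form $\omega_Z^{n-1}$ extends to a resolution of $Z$. The rational map from $D$ to that resolution is defined in codimension one, so this form pulls back to a regular form on $D$. For a linearized $\pi$-ample line bundle $\mathcal L$, put
$$c=\omega_Z^{n-1}\cup c_1(\mathcal L|_D)\in H^1(D,K_D).$$
This class has weight $n-1$.

Adjunction and Grauert–Riemenschneider vanishing give
$$H^1(\widetilde X,K_{\widetilde X}(D))\cong H^1(D,K_D).$$
Lift $c$, restrict to $X_{\rm reg}$, and divide by $\omega^n$. We obtain a class
$$c'\in H^1(X_{\rm reg},\mathcal O)=H^2_S(X,\mathcal O)$$
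of weight $-1$, annihilated by the ideal of $Z$.

The two-dimensional normal ring $\mathcal O_{X,z}$ is Gorenstein. Hence $H^2_z(\mathcal O_{X,z})$ has a simple socle, which lies in every nonzero submodule. We claim that $c'_z$ generates this socle.

After localizing at $z$, the map $c\mapsto c'\omega^n$ is, up to sign, the connecting map
$$H^1(D_z,K_D)\longrightarrow H^2_{\pi^{-1}(z)}(K_{\widetilde X})\cong H^2_z(K_X)$$
of the adjunction sequence. By Grothendieck duality this is the Matlis dual of $\mathcal O_{X,z}\to H^0(D_z,\mathcal O)$. In other words, it is the Serre trace of the curve $D_z$ over $\mathbb C(Z)$, followed by the inclusion of the socle. The trace of $c$ is $\deg(\mathcal L|_{D_z})\,\omega_Z^{n-1}\ne0$. This proves the claim.

**Step 3: $X$ has a rational singularity at $z$.**

Put $\mathcal G=R\pi_*\mathcal O_{\widetilde X}$. Grauert–Riemenschneider vanishing and local duality give $H^i_T(X,\mathcal G)=0$ for every closed $T$ and $i<\operatorname{codim}T$. So there is an exact sequence
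$$0\to H^1(\widetilde X,\mathcal O)\to H^1(X_{\rm reg},\mathcal O)\to H^2_S(X,\mathcal G).$$

Suppose that the singularity at $z$ is not rational. Then the first term has nonzero localization at $z$, and this localization contains $c'_z$ by Step 2. The image of $c'$ in the last term is therefore supported on a closed set $T\subsetneq Z$. Since $\operatorname{codim}T\ge3$,
$$\Gamma_TH^2_S(X,\mathcal G)=H^2_T(X,\mathcal G)=0.$$
Thus $c'$ is a nonzero element of $H^1(\widetilde X,\mathcal O)$ of weight $-1$, contradicting Step 1.

**Step 4.** The non-rational locus of $X$ has codimension at least $3$. Let $E$ be the Euler vector field. By Lemma 2.1, the form $\theta=\iota_E\omega$ extends to $\widetilde X$. So does $\omega=d\theta$. ∎

## 3. Lines through a general point

Let $Y$ be an irreducible conical Poisson variety with finitely many leaves and weights in $\frac12\mathbb Z$. A *line* is a morphism $\gamma:\mathbb A^1\to Y$ with $\deg(f\circ\gamma)\le j$ for every function $f$ of weight $j$. It is *short* if this inequality is strict for all $j>0$. Both conditions can be checked on homogeneous generators.

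**Proposition 3.1.** *There is a dense open subset $Y^\circ$ of the open leaf such that every line with $\gamma(0)\in Y^\circ$ has the following properties.*

1. *$\omega(E,\gamma'(0))=0$.*
2. *If $\gamma'(0)=0$, or if $\gamma$ is short, then $\gamma$ is constant.*

*The same holds over any algebraically closed extension of $\mathbb C$.*

*Proof.* Lines form a scheme of finite type, and each way of violating (1) or (2) defines a constructible subset of it. We must show that none of these subsets dominates $Y$ under $\gamma\mapsto\gamma(0)$. The statement over extension fields then follows from the Nullstellensatz.

Consider a family of lines $\Gamma:T\times\mathbb A^1\to Y$, with $T$ smooth, affine and irreducible, such that $\Gamma(\cdot,0)$ maps dominantly to the open leaf. By Section 2, $\theta$ pulls back to a regular form under any dominant morphism from a smooth irreducible variety. Hence
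$$\Gamma^*\theta=g(\zeta)\,d\zeta+\beta(\zeta),\qquad g\in\mathcal O(T)[\zeta],\quad\beta\in\Omega^1(T)[\zeta].$$

Normalize the action by $f(v\cdot x)=v^{2j}f(x)$ for $f$ of weight $j$. The degree condition says that $(t,v)\mapsto v\cdot\Gamma(t,v^{-2})$ extends across $v=0$. Since $\theta$ has weight $1$ and $\theta(E)=0$, its pullback under this map is
$$-2v^{-1}g(v^{-2})\,dv+v^2\beta(v^{-2}).$$
Regularity forces $g=0$ and $\beta=\beta_0+\zeta\beta_1$. The equality $g(0)=0$ is (1). Differentiating gives
$$\iota_{\partial_\zeta}\Gamma^*\omega=\beta_1.\tag{3.1}$$

If $\gamma'(0)=0$ throughout the family, then (3.1) at $\zeta=0$ gives $\beta_1=0$. If all the lines are short, then $v^{2M-1}\cdot\Gamma(t,v^{-4M})$ extends across $v=0$ for large $M$. The corresponding pullback of $\theta$ is $v^{4M-2}\beta_0+v^{-2}\beta_1$, so again $\beta_1=0$.

In both cases (3.1) says that $\partial_\zeta\Gamma$ is $\omega$-orthogonal to the image of $d\Gamma$. Since $d\Gamma$ is generically surjective, $\partial_\zeta\Gamma=0$. ∎

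## 4. Proof of Theorem C

For homogeneous $b$ of weight $\Delta_b$, write $b_n=b_{(n+\Delta_b-1)}$. This operator lowers weight by $n$. Let $\varepsilon:V\to V_0=\mathbb C$ be the projection, and put
$$\langle a,b\rangle=\varepsilon(Y(a,z)b)\big|_{z=1}.$$
For homogeneous vectors this vanishes unless $\Delta_a+\Delta_b\in\mathbb Z$.

This pairing is nondegenerate on both sides. Suppose that $\langle V,b\rangle=0$; we may take $b$ of definite parity. Replacing $a$ by $L_{-1}^ka$ shows that each Laurent polynomial $\varepsilon(Y(a,z)b)$ vanishes. The vectors $a_{(n)}b$ span the ideal generated by $b$, so simplicity gives $b=0$. The other side follows in the same way using skew-symmetry.

The next lemma uses modular forms to constrain $V_1$, in the spirit of Dong and Mason [DM].

**Lemma 4.1.** *If $J\in V_1$ is even and $J_1V_1=0$, then $L_1J=0$.*

*Proof.* Skew-symmetry gives $J_0J=0$. Since also $J_1J=0$, all modes of $J$ commute.

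From $\varepsilon J_1=0$ and $[J_1,Y(a,z)]=Y((zJ_0+J_1)a,z)$ we get
$$\langle(J_0+J_1)a,b\rangle=-\langle a,J_1b\rangle.$$
The operator $J_1$ is locally nilpotent. By nondegeneracy, $J_0+J_1$ has no nonzero eigenvalue on $\bigoplus_{\Delta'\le\Delta}V_{\Delta'}$. Hence $J_0$ is nilpotent on each $V_\Delta$.

Let $\varrho=\exp(\sum_{j\ge1}c_jL_j)$ be Zhu's change of coordinate, which satisfies $c_1\ne0$ and
$$\varrho\,Y(a,z)\varrho^{-1}=Y(e^{zL_0}\varrho a,e^z-1).$$
Put $\tau(v)=\operatorname{str}_V(\varrho v)_0\,q^{L_0}$, where the zero mode is extended linearly and is zero for non-integral weights.

Let $\mathcal M=\bigoplus_k\mathcal M_k$ be the Noetherian ring of holomorphic modular forms for $\Gamma(N)$. Zhu's recursion, in its twisted and super form [Z, DLM, MTZ], gives
$$\tau(a_{(0)}b)=0\quad(\Delta_a\in\mathbb Z),\qquad
\tau(a_{(-2)}b)=\sum_{k\ge2}e_k\,\tau(a_{(k-2)}b).\tag{4.1}$$
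Here $e_k\in\mathcal M_k$ is a multiple of an ordinary or twisted Eisenstein series, depending on $\Delta_a$ modulo $\mathbb Z$.

For the finite group $G=\langle e^{2\pi iL_0}\rangle$, the space $R_V/\{R_V^G,R_V\}$ is finite-dimensional ([ES]; [L, Corollary 3.1]). So every vector of sufficiently large weight is a sum of vectors of the two types on the left sides of (4.1). Introduce a variable $x$. It follows that the elements $\tau(v)x^{\Delta_v}$ generate a finitely generated graded module over $\bigoplus_k\mathcal M_kx^k$.

Suppose that $L_1J\neq0$. Then $\varrho J=J+c\mathbf1$ with $c\ne0$. Since the modes of $J$ commute,
$$\varrho(J_{-1}^n\mathbf1)=(J_{-1}+c)^n\mathbf1.$$
For $k\geq1$, each term of the zero mode of $J_{-1}^k\mathbf1$ contains a factor $J_m$ with $m\ge0$. This zero mode is therefore nilpotent on each $V_\Delta$. Thus $\tau(J_{-1}^n\mathbf1)=c^n\tau(\mathbf1)$, and $\tau(\mathbf1)=1+\cdots$ is nonzero.

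The submodule generated by all $\tau(\mathbf1)x^n$ is finitely generated. For large $n$ this yields an identity $1=\sum_{k=1}^n g_k$ with $g_k\in\mathcal M_k$. This is impossible, because modular forms of distinct weights are linearly independent. ∎

By Lemma 4.1, the functional $L_1$ vanishes on the radical of the symmetric form $a_1b$ on the even part of $V_1$. Choose an even $h\in V_1$ with $L_1=2h_1$ on $V_1$. Adding $L_{-1}h$ to the conformal vector gives Virasoro operators
$$L_n'=L_n-(n+1)h_n,\qquad \varepsilon L'_n=0\quad(n=-1,0,1).$$
We must show that $L'_0$ defines a grading of the required kind.

Put $\Lambda=L_0-2h_0$. The commutator formula for $L_1'-L_0'$ gives
$$\langle(L'_0+L'_1)a,b\rangle=\langle a,(L'_0-L'_1)b\rangle.$$
Also $\langle h_0a,b\rangle=-\langle a,h_0b\rangle$. Adding the two identities, we find
$$\langle(L_0+L_1')a,b\rangle=\langle a,(\Lambda-L_1')b\rangle.$$
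Since $[L_0,L_1']=[\Lambda,L_1']=-L_1'$, the nondegenerate pairing $P(a,b)=\langle e^{L_1'}a,e^{-L_1'}b\rangle$ satisfies
$$P(L_0a,b)=P(a,\Lambda b).$$

Let $0\neq b\in V_\Delta$ be a generalized eigenvector of $\Lambda$ with eigenvalue $\mu$. It is $P$-orthogonal to $V_{\Delta'}$ for all $\Delta'\ne\mu$. By nondegeneracy, $\mu\ge0$ and $\mu+\Delta\in\mathbb Z$. Moreover $(\Lambda-\mu)b$ is orthogonal to all of $V$, so it is zero. Therefore
$$L_0'b=\tfrac12(\Delta+\mu)\,b.$$
Hence $L_0'$ is semisimple with eigenvalues in $\frac12\mathbb Z_{\ge0}$, its eigenspaces are finite-dimensional, and its kernel is $\mathbb C\mathbf1$.

Finally, $\varepsilon L_1'=0$ says that $L_1'$ kills the new weight-one space. By Haisheng Li's criterion [Li], there is an invariant bilinear form with $(\mathbf1,\mathbf1)=1$. (The criterion and its proof carry over to half-integer weights and superalgebras: $\varepsilon$ is a vacuum-like vector in the contragredient module, and so defines a module map from $V$ to it.) The form is nondegenerate because $V$ is simple. ∎

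## 5. Matrix coefficients attached to a point

From now on we use the conformal structure of Theorem C and assume that $X=X_V$ is not a point. Fix irreducible components $Y$ and $Y'$ of $X$, possibly equal. Fix a closed point $y\in Y'^\circ$ that lies on no component other than $Y'$.

Put $A=\mathbb C[Y]$, $\widehat A=\prod_jA_j$ and $\overline V=\prod_\Delta V_\Delta$. The ring $\widehat A$ is a domain. The map $V\to R_V\to A$, written $b\mapsto\bar b$, extends to $\operatorname{pr}:\overline V\to\widehat A$. It satisfies
$$\operatorname{pr}(b_nv)=0\quad(n<-\Delta_b),\qquad \operatorname{pr}(b_{-\Delta_b}v)=\bar b\operatorname{pr}(v),\tag{5.1}$$
$$\operatorname{pr}(b_{1-\Delta_b}v)=\{\bar b,\operatorname{pr}(v)\}\quad(b\text{ even}).\tag{5.2}$$

The invariant form identifies $\overline V$ with $V^*$. Invariance reads
$$(b_nu,v)=\pm e^{\pi i\Delta_b}\sum_{j\geq0}\frac1{j!}\big(u,(L_1^jb)_{-n}v\big),$$
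with sign $+$ for even $b$. Define $w\in\overline V$ by $(w,v)=e^{-\pi i\Delta_v}v(y)$, where $v(y)$ is the value at $y$ of the class of $v$ in $R_V$. Then $w=\mathbf1+\cdots$, and
$$b_nw=0\quad(n>\Delta_b),\qquad b_{\Delta_b}w=b(y)\,w.\tag{5.3}$$

### Words

A *word* is a formal product $u=b^1_{n_1}\cdots b^k_{n_k}$ of modes of homogeneous vectors. Put $\Phi(u)=\operatorname{pr}(uw)\in\widehat A$, and define
$$d(u)=\sum_j\Delta_{b^j},\qquad n(u)=\sum_jn_j,\qquad m(u)=\max_{0\le j\le k}(n_{j+1}+\dots+n_k).$$
The *degree* and *order* of $u$ are
$$\delta(u)=\tfrac12\big(d(u)-n(u)\big),\qquad o(u)=d(u)+n(u)-2m(u).$$
We have $o(u)\ge\sum_j(\Delta_{b^j}-|n_j|)$, with equality when all negative modes stand to the left of all nonnegative modes.

Choose homogeneous strong generators $a^i$ of weights $\Delta_i>0$. Let $\mathcal P$ be the free supercommutative $A$-algebra on variables $\alpha^i_n$, where $n\in\Delta_i+\mathbb Z$ and $|n|<\Delta_i$, with the parity of $a^i$. Extend the notation by
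$$\alpha^i_{-\Delta_i}=\bar a^i,\qquad\alpha^i_{\Delta_i}=a^i(y),\qquad\alpha^i_n=0\quad(|n|>\Delta_i).$$
Give $A_j$ bidegree $(\delta,o)=(j,0)$, and give $\alpha^i_n$ bidegree $\big(\frac12(\Delta_i-n),\,\Delta_i-|n|\big)$. Every variable has positive degree and positive integral order.

For a word $u$ in modes of the generators, let $\bar u\in\mathcal P$ be obtained by replacing each $a^i_n$ by $\alpha^i_n$. It has degree $\delta(u)$ and order at most $o(u)$.

Totally order the modes $a^i_n$ so that they fall into four consecutive blocks:
$$n\le-\Delta_i,\qquad-\Delta_i<n<0,\qquad0\le n<\Delta_i,\qquad n\ge\Delta_i.$$
Define an $A$-linear map $\Psi:\mathcal P\to\widehat A$ by $\Psi(\bar u)=\Phi(u)$, for ordered words $u$ in the two middle blocks with no repeated odd letter. By (5.1) and (5.3), the same formula holds for all ordered words with no repeated odd letter. Note that
$$\Psi(1)=1+\cdots\ne0.\tag{5.4}$$

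Let $H(\delta,o)$ be the image under $\Psi$ of the part of $\mathcal P$ of degree at most $\delta$ and order at most $o$. This space is finite-dimensional. It is therefore closed under infinite sums that are finite in each component of $\widehat A$.

**Lemma 5.1.**

1. *For every word $u$, we have $\Phi(u)\in H(\delta(u),o(u))$.*
2. *For every word $u$ in the generators, we have $\Phi(u)-\Psi(\bar u)\in H(\delta(u)-\frac12,\,o(u)-1)$.*

*Proof.* We use induction on $d(u)$.

For (2), sort $u$ by adjacent transpositions. If $a_pb_q$ is out of order, then $p\ge0$ or $q\le0$. So in a word $u'a_pb_qu''$, the partial sum $q+n(u'')$ is at most one of the two partial sums $n(u'')$ and $p+q+n(u'')$. Consequently, neither exchanging the two letters nor replacing them by a single mode of index $p+q$ decreases $m$. Now
$$[a_p,b_q]=\sum_{j\ge0}\binom{p+\Delta_a-1}{j}(a_{(j)}b)_{p+q}.$$
Each correction term has the same $n$, no smaller $m$, and $d$ smaller by at least $1$. By the inductive hypothesis (1), it lies in the required space. A repeated odd letter is treated in the same way, using $a_p^2=\frac12[a_p,a_p]$.

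For (1), write each vector occurring in $u$ as a sum of normally ordered products of derivatives of generators, and expand in modes. This expresses $u$ as a sum of words in the generators that is finite on each $V_\Delta$. The expansion preserves $n$, does not increase $d$, and does not decrease $m$. Now apply (2). ∎

### Relations

Let $f$ be a polynomial relation among the classes of the $a^i$ in $R_V$, of weight $d$ and of definite parity. Define $f_n\in\mathcal P$ by
$$f\Big(\sum_n\alpha^1_n\zeta^n,\ \sum_n\alpha^2_n\zeta^n,\ \dots\Big)=\sum_nf_n\zeta^n.$$
Then $f_n$ has degree $(d-n)/2$ and order at most $d-|n|$. Let $f_n^{\rm top}$ be its component of order exactly $d-|n|$. Below, a *monomial* means a nonzero monomial in the variables of $\mathcal P$.

**Lemma 5.2.** *For every monomial $g$,*
$$\Psi(f_ng)\in H\Big(\delta(g)+\frac{d-n}2-\frac12,\ \ o(g)+d-|n|-1\Big).$$

*Proof.* Write the ordered word representing $g$ as $u_-u_+$, where $u_-$ consists of its negative modes. For any word $u'$ with $n(u')=n$, we have $m(u_-u'u_+)\ge n(u_+)+\max(0,n)$. Hence
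$$\delta(u_-u'u_+)=\delta(g)+\frac{d(u')-n}{2},\qquad o(u_-u'u_+)\le o(g)+d(u')-|n|.$$

Let $v\in V_d$ be obtained by evaluating $f$ on the generators with normally ordered products. Expand $v_n$ in modes of the generators. By Lemma 5.1(2), $\operatorname{pr}(u_-v_nu_+w)$ equals $\pm\Psi(f_ng)$ modulo the stated space.

On the other hand, $v\in C_2(V)$, so $v$ is a sum of vectors $b_{(-2)}c$ with $\Delta_b+\Delta_c=d-1$. Thus $v_n$ is also a sum of words $u'$ with $d(u')=d-1$. By Lemma 5.1(1), $\operatorname{pr}(u_-v_nu_+w)$ itself lies in the stated space. ∎

### Derivatives

Let $B$ be the localization of $A$ at all nonzero homogeneous elements. Then $B=\Bbbk[t^{\pm1}]$, where $\Bbbk$ is a field of weight zero and $t$ has positive weight. Every graded $B$-module is free. Put
$$F=\operatorname{Frac}A=\Bbbk(t),\qquad\mathcal P_B=B\otimes_A\mathcal P,\qquad\mathcal P_F=F\otimes_A\mathcal P.$$
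Extend $\Psi$ to an $F$-linear map $\mathcal P_F\to F\otimes_A\widehat A$. Derivations of $F$ act on the target.

Let $\partial_0=E$. Let $\partial_1,\dots,\partial_l$ be the partial derivatives with respect to a transcendence basis of $\Bbbk$, extended by $\partial_jt=0$. These commuting derivations have weight zero and form a basis of $\operatorname{Der}F$. Since $Y$ is generically symplectic, we can write
$$\partial_j=\sum_{a^i\text{ even}}b_{ji}\{\bar a^i,\cdot\},\qquad b_{ji}\in B_{1-\Delta_i}.$$
Define
$$\eta_j=\sum_{a^i\text{ even},\ \Delta_i\ge1}b_{ji}\,\alpha^i_{1-\Delta_i}\in\mathcal P_B.$$
This element has bidegree $(\frac12,1)$.

Left multiplication of a word by $a^i_{1-\Delta_i}$ raises its degree by $\Delta_i-\frac12$ and its order by at most $1$. By (5.2) and Lemma 5.1(2), for each monomial $g$ we have
$$\partial_j\Psi(g)=\Psi(\eta_jg+r_{j,g}),$$
where $r_{j,g}\in\mathcal P_B$ has degree at most $\delta(g)+\frac12$ and order at most $o(g)$. The terms with $\Delta_i=\frac12$ are included in $r_{j,g}$. Define
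$$\nabla_j(cg)=\partial_j(c)\,g+c\,(\eta_jg+r_{j,g})\qquad(c\in F).\tag{5.5}$$
Then $\Psi\nabla_j=\partial_j\Psi$ on $\mathcal P_F$.

## 6. Existence of conics

Let $\mathfrak q\subset\mathcal P_B$ be the ideal generated by all the $f_n$, and let $\mathfrak c$ be the ideal generated by all the $f_n^{\rm top}$. The first describes conics and the second describes pairs of lines. Write $\eta=(\eta_0,\dots,\eta_l)$, and let $\xi\in Y(\overline F)$ be the geometric generic point.

**Lemma 6.1.** *The algebra $\mathcal P_B/\mathfrak c$ is a finitely generated $B[\eta]$-module, and $\eta_0$ is nilpotent in it.*

*Proof.* The terms of $f_n^{\rm top}$ are the terms of $f_n$ whose indices are all nonpositive or all nonnegative. So an $\overline F$-point of $\mathcal P_B/\mathfrak c$ over $B$ gives two lines in $X$:
$$a^i(\gamma_1(\zeta))=\sum_{n\le0}\alpha^i_n\zeta^{\Delta_i+n},\qquad a^i(\gamma_2(\zeta))=\sum_{n\ge0}\alpha^i_n\zeta^{\Delta_i-n}.$$
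All odd variables vanish at such a point. The lines start at $\xi$ and $y$. Each of these points lies on only one component, so the lines lie in $Y$ and $Y'$ respectively. By the definition of $\eta_j$,
$$\eta_j=\sum_i b_{ji}\,d\bar a^i(\gamma_1'(0))=\pm\,\omega(\partial_j,\gamma_1'(0)).$$
Proposition 3.1(1) gives $\eta_0=0$.

Suppose that all $\eta_j$ vanish. Then $\gamma_1'(0)=0$, so $\gamma_1$ is constant by Proposition 3.1(2). In particular all $\alpha^i_0$ vanish. Hence $\gamma_2$ is short, and so it is constant too. Thus all the variables vanish.

By the Nullstellensatz, $\eta_0$ is nilpotent modulo $\mathfrak c$, and every variable is nilpotent modulo $\mathfrak c+(\eta)$. These statements descend from $F$ to $B$ because graded $B$-modules are free. Nakayama's lemma for the grading by order gives finite generation. ∎

**Proposition 6.2.** *The ideal $\mathfrak q$ is proper.*

*Proof.* Assume that $\mathfrak q=\mathcal P_B$. Let $\mathcal N\subset\mathcal P_F$ be the kernel of $\Psi$. By (5.4), $1\notin\mathcal N$. Let $\mathcal N_p$ be the part of $\mathcal N$ of order at most $p$. It is finite-dimensional over $F$.

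**Step 1: initial forms.** The top weight on $A$ extends to a degree function on $F$, with $\operatorname{gr}F=B$. For real $\sigma\ge0$, put
$$\deg_\sigma\Big(\sum_gc_gg\Big)=\max_g\big(\deg c_g+\delta(g)+\sigma\,o(g)\big),$$
where $g$ runs over monomials. Let $\operatorname{in}_\sigma\nu\in\mathcal P_B$ denote the leading part of $\nu\in\mathcal P_F$.

For an $F$-subspace $W$, let $\operatorname{in}_\sigma W$ be the span of the initial forms of its elements. This is a $B$-module graded by $\delta+\sigma o$, and each of its nonzero homogeneous elements is an initial form. Elements with $B$-independent initial forms are $F$-independent, so
$$\operatorname{rank}_B\operatorname{in}_\sigma W\le\dim_FW.\tag{6.1}$$

Lemma 5.2 gives $\mathfrak q\subset\operatorname{in}_0\mathcal N$. For $\sigma>0$, Lemma 5.2 and (5.5) give
$$\mathfrak c^{\le p}\subset\operatorname{in}_\sigma\mathcal N_p,\qquad\eta_j\operatorname{in}_\sigma\mathcal N_p\subset\operatorname{in}_\sigma\mathcal N_{p+1},\tag{6.2}$$
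where the superscript bounds the order.

Call $\sigma$ *trivial* if $\operatorname{in}_\sigma\mathcal N=\mathcal P_B$. By assumption, $0$ is trivial.

Triviality is an open condition. To see this, choose finitely many monomials generating $\mathcal P_B/\mathfrak c$ over $B[\eta]$. If $\sigma$ is trivial, each of them equals $\operatorname{in}_\sigma\nu$ for some $\nu\in\mathcal N$. These equalities persist for nearby $\sigma'>0$, and then $\sigma'$ is trivial by (6.2).

Let $[0,\sigma_0)$ be the maximal interval of trivial values starting at $0$. Then $0<\sigma_0\le\infty$, and $\sigma_0$ is not trivial if it is finite.

**Step 2: the limit from below.** For fixed $\nu$, the form $\operatorname{in}_\sigma\nu$ becomes constant as $\sigma$ increases to $\sigma_0$. Call this bihomogeneous element $\operatorname{in}_*\nu$. Let $M_p$ be the span of the $\operatorname{in}_*\nu$ with $\nu\in\mathcal N_p$. We claim that
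$$\bigcup_pM_p=\mathcal P_B.\tag{6.3}$$

First we show that $\operatorname{rank}_BM_p\ge\dim_F\mathcal N_p$. Write a basis of $\mathcal N_p$ as a matrix whose columns are indexed by monomials. Choose a maximal minor, with column set $S$, that maximizes
$$\deg(\text{minor})+\sum_{g\in S}\deg_\sigma g$$
for all $\sigma<\sigma_0$ sufficiently close to $\sigma_0$. This is possible because we are comparing finitely many affine functions of $\sigma$. By Cramer's rule, the echelon basis $\nu_g=g+\sum_{g'\notin S}c_{gg'}g'$, for $g\in S$, satisfies $\deg_\sigma\nu_g=\deg_\sigma g$. So its initial forms are independent.

Next, the modules $M_p$ also satisfy (6.2). Therefore $\bigoplus_p(M_p/\mathfrak c^{\le p})x^p$ is a submodule of $\bigoplus_p(\mathcal P_B/\mathfrak c)^{\le p}x^p$ over the Noetherian ring $B[x,x\eta]$. The latter module is finitely generated by Lemma 6.1. Hence there are finitely many $\nu_k\in\mathcal N_{p_k}$ such that every $M_p$ is spanned over $B$ by $\mathfrak c^{\le p}$ and the elements $\eta^\beta\operatorname{in}_*\nu_k$ with $|\beta|\le p-p_k$.

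Choose $0<\sigma<\sigma_0$ with $\operatorname{in}_\sigma\nu_k=\operatorname{in}_*\nu_k$ for all $k$. By (6.2), $M_p\subset\operatorname{in}_\sigma\mathcal N_p$ for all $p$. By (6.1) and the rank bound just proved, the quotient is a graded $B$-module of rank zero, so it vanishes. Since $\sigma$ is trivial, (6.3) follows.

In particular, every monomial equals $\operatorname{in}_*\nu$ for some $\nu\in\mathcal N$.

**Step 3: $\sigma_0$ is finite and rational.** If $\sigma_0=\infty$, then $\operatorname{in}_*\nu$ has the same order as $\nu$. An element $\nu\in\mathcal N$ with $\operatorname{in}_*\nu=1$ would then lie in $F^\times$, contradicting $1\notin\mathcal N$. If $\sigma_0$ is finite and irrational, then $\operatorname{in}_{\sigma_0}=\operatorname{in}_*$. By (6.3), $\sigma_0$ would be trivial, which is also impossible.

So $\sigma_0$ is a positive rational number, and
$$G=\mathcal P_B/\operatorname{in}_{\sigma_0}\mathcal N$$
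is a nonzero, finitely generated $B[\eta]$-module.

If $\operatorname{in}_*\nu$ is a monomial $g$, then $\operatorname{in}_{\sigma_0}\nu$ equals $g$ plus terms of strictly larger order. By iteration, $G$ is spanned by monomials of order at least $p$, for any given $p$. For large $p$ these monomials lie in $\mathfrak c+(\eta)$, by Lemma 6.1. Hence
$$G=(\eta)\,G.\tag{6.4}$$

**Step 4: involutivity.** Put $s=\frac12+\sigma_0$. Filter the ring $\mathcal D=F\langle\partial_0,\dots,\partial_l\rangle$ by
$$\deg(c\,\partial^\beta)=\deg c+s|\beta|.$$
The indices lie in $\frac1e\mathbb Z$ for some integer $e\geq1$, and $[\mathcal D_\lambda,\mathcal D_\mu]\subset\mathcal D_{\lambda+\mu-s}$. The associated graded ring is a polynomial ring $B[\boldsymbol\eta_0,\dots,\boldsymbol\eta_l]$, with Poisson bracket
$$\{\boldsymbol\eta_j,c\}=\partial_jc,\qquad\{\boldsymbol\eta_i,\boldsymbol\eta_j\}=0.$$
By (5.5), the filtration induced by $\deg_{\sigma_0}$ makes $\Psi(\mathcal P_F)$ a filtered $\mathcal D$-module. Its associated graded module is $G$, on which $\boldsymbol\eta_j$ acts as $\eta_j$.

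We use Gabber's theorem [Ga] in the following form. Let $\mathcal R$ be an algebra flat over $\mathbb Q[\hbar]/(\hbar^2)$, with $\mathcal R/\hbar$ commutative and Noetherian. Let $\mathcal E$ be a finitely generated $\mathcal R$-module that is flat over $\mathbb Q[\hbar]/(\hbar^2)$. Then the radical of the annihilator of $\mathcal E/\hbar$ is closed under the Poisson bracket.

Form the Rees ring and Rees module of our filtrations, with Rees parameter $x$ of degree $1/e$. Put $\hbar=x^{es}$ and reduce modulo $\hbar^2$. Flatness holds because Rees modules have no $x$-torsion. The finiteness hypotheses hold because $x$ is now nilpotent and they hold modulo $x$. We conclude that
$$I=\sqrt{\operatorname{Ann}G}\subset B[\boldsymbol\eta]$$
is closed under the Poisson bracket.

By Lemma 6.1, $\boldsymbol\eta_0\in I$. So $I$ is stable under $\{\boldsymbol\eta_0,\cdot\}$, which is the Euler derivation of the coefficient ring $B$. The ideal $I$ is also homogeneous for the total degree. It is therefore homogeneous for the degree in $\boldsymbol\eta$.

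Since $G\ne0$, the ideal $I\cap B$ is a proper graded ideal of $B$, so it is zero. Thus $I\subset(\boldsymbol\eta)$. But by (6.4) and Nakayama's lemma, some element of $1+(\boldsymbol\eta)$ annihilates $G$. This is a contradiction. ∎

**Proof of Theorems A and D.** Both are clear if $X$ is a point. Otherwise, Proposition 6.2 shows that $\mathcal P_B/\mathfrak q$ is a nonzero graded, hence free, $B$-module. So it has an $\overline F$-point over $B$. The formulas
$$a^i(\gamma(\zeta))=\sum_{|n|\le\Delta_i}\alpha^i_n\zeta^{\Delta_i+n}$$
then define a conic in $X$ over $\overline F$, with $\gamma(0)=\xi$ and $\gamma(\infty)=y$.

The curve $\mathbb A^1$ is irreducible, and $Y$ is the only component containing $\xi$. Hence $\gamma$ lies in $Y$. If a function $f$ of weight $j$ vanishes on $Y$, then $f(\gamma(\zeta))=0$, and the coefficient of $\zeta^{2j}$ gives $f(y)=0$. Thus $y\in Y$. Since $y$ lies only on $Y'$, we get $Y=Y'$. The two components were arbitrary, so $X$ is irreducible.

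By Theorem B, the normalization of $X$ has symplectic singularities, and these are rational and Gorenstein [B]. This proves Theorem A.

The pairs joined by a conic form a constructible subset of $X\times X$. We have shown that its fibre over each $y\in X^\circ$ is dense in $X$. So it contains a dense open set, which proves Theorem D. ∎

## 7. Affine vertex algebras and W-algebras

**Corollary 7.1.** *Let $\mathfrak g$ be a simple Lie algebra and let $k\ne-h^\vee$.*

1. *If $X_{L_k(\mathfrak g)}$ lies in the nilpotent cone, then it is the closure of a single nilpotent orbit.*
2. *Every quasi-lisse simple W-algebra $\mathcal W_k(\mathfrak g,f)$ has irreducible associated variety.*

*Proof.* Both algebras are simple VOAs of CFT type; for the W-algebra we use the Dynkin grading. In (1), the symplectic leaves are nilpotent orbits, of which there are finitely many. Now apply Theorem A. ∎
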